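# A Polynomial-Time Methodology for Robust Regression with Arbitrary Designs & a Constant Fraction of Outliers

Claude

*Autonomous unpublished manuscript*

## Abstract

Quantile regression is easy to compute, but one outlier at a leverage point can ruin it. High-breakdown methods such as least trimmed squares withstand such outliers, but are NP-hard even to approximate. Known polynomial-time methods that tolerate a constant fraction of outliers require either a regular design or randomly placed outliers. This paper shows that neither requirement is needed when the *sizes* of the outliers are random. For example, the outliers may be independent and unimodal about zero, with any scales, skewness and tails. For every $n\times p$ design and every placement of $k$ such outliers, a randomized deletion algorithm using at most $n+1$ weighted least squares fits gives up only $O(k+p\log^2 n)$ observations in expectation. The best known worst-case guarantee is of order $kp/\log p$. The consequences include (1) a constant-factor oracle inequality for truncated least squares, (2) exact recovery from a constant fraction of outliers when the other observations are noiseless, and (3) consistent fitted values under autoregressive Gaussian errors with no condition on the design. The guarantee degrades linearly as the outliers become less random, and a polynomial degradation is shown to be unavoidable unless NP = RP.

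**Keywords**: high-breakdown regression, least trimmed squares, leverage points, masking, smoothed analysis, time series errors.

## 1 Introduction

Regression is often applied to predictors that satisfy no convenient distributional assumption. Paleoclimate reconstruction is one example, since proxy series are numerous and irregular and the errors are serially correlated. Janson and Rajaratnam (2014) sought robustness in this setting by replacing generalized least squares with quantile regression under autoregressive errors.

The protection that quantile regression offers depends on the design. Outliers at leverage points pull the fit toward themselves and so hide their own residuals, an effect known as masking. Downweighting leverage points helps, but the fraction of outliers tolerated still tends to zero as the dimension $p$ grows (Maronna, Bustos and Yohai 1979).

Least median of squares and least trimmed squares (Rousseeuw 1984) solve the statistical problem at the price of a nonconvex optimization. The algorithms used in practice (Rousseeuw and Van Driessen 2006) do not inherit the guarantees of the estimators (Hawkins and Olive 2002). In the worst case this cannot be repaired: when 99% of the observations lie on a hyperplane, it is NP-hard to fit 1% of them (Guruswami and Raghavendra 2009). With $k$ outliers, the best known polynomial-time guarantee leaves $O(kp/\log p)$ observations unfitted (Berman and Karpinski 2002). Subspace recovery methods tolerate a fraction of order $1/p$ (Hardt and Moitra 2013). Randomly perturbing the outliers improves this to order $\ell/p$, in time exponential in $\ell$ (Bhaskara et al. 2019).

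A constant fraction has been reached in two ways. The first is to restrict the design, by restricted isometry, spreadness or moment conditions (Candès and Tao 2005; Klivans, Kothari and Meka 2018; d'Orsi, Novikov and Steurer 2021). For well-conditioned sub-Gaussian designs and symmetric unimodal errors, Compton and Schramm (2026) allow all but a vanishing fraction of the errors to be large. The second way is to allow a general design but place the outliers at random (Chen et al. 2021; Diakonikolas, Park and Tzamos 2021). Both exclude the situation that high-breakdown methods were built for, in which the outliers occupy nearly all the rows that carry information about some direction.

This paper treats that situation. The design and the positions of the outliers are arbitrary, as are their signs and orders of magnitude. Only their precise values are random. To our knowledge, Theorem 1 is the first polynomial-time guarantee in this setting that tolerates a fraction of outliers independent of $p$. It involves no condition number and no bound on the sizes of the outliers.

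Several ingredients are borrowed. Deleting points with probability proportional to a score is the filtering idea of algorithmic robust statistics (Diakonikolas and Kane 2023). Capping leverages by downweighting few rows follows Cohen et al. (2015). Limiting what an algorithm's choices reveal about one observation is the principle behind adaptive data analysis (Dwork et al. 2015). The new elements are the deletion rule and Lemma 2, which bounds the total harm one outlier can do, however it is masked.

Section 2 presents the model and the algorithm, and Section 3 gives the main theorem. Section 4 treats serially correlated errors. Section 5 shows that the randomness of the outliers is needed, and Section 6 concludes. Proofs are in the Appendix.

## 2 Methodology

### 2.1 Theory of High-Breakdown Regression

Let $X$ be an $n\times p$ matrix with rows $x_j^\top$, where $n\ge2$, and let $y\in\mathbb R^n$. For $\theta>0$ the truncated least squares criterion is

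$$Q_\theta(\beta)=\sum_{j=1}^n\min\Big\{1,\frac{(y_j-x_j^\top\beta)^2}{\theta^2}\Big\}.\tag{2.1}$$

Its limit $Q_0(\beta)$ counts the nonzero residuals. If $Q_\theta(\beta)\le m$, then the $n-m$ smallest squared residuals sum to at most $m\theta^2$. Bounds on (2.1) therefore give bounds for least trimmed squares. Throughout, $C$ and $c$ denote positive absolute constants.

### 2.2 Modelling the Outliers

Let $\mathcal S$ be a set of $k$ indices and let $\kappa\ge1$. The model is

$$y=X\beta^*+\varepsilon+\gamma,\qquad \gamma_i=a_iU_i^{1/\kappa}\ \ (i\in\mathcal S),\qquad \gamma_j=0\ \ (j\notin\mathcal S),\tag{2.2}$$

where the $U_i$ are independent and uniform on $(0,1)$. The quantities $X,\beta^*,\varepsilon,\mathcal S$ and $a_i\ne0$ are fixed and arbitrary. By conditioning, they may also be random and mutually dependent, provided they are independent of the $U_i$. Only $X$ and $y$ are observed.

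*Remark:* Mixing over $a_i$ gives exactly the $\kappa$-unimodal laws of Olshen and Savage (1970). For $\kappa=1$ these are, by Khinchine's theorem, all laws unimodal about zero. They include the Cauchy law, the one-sided exponential law, and the asymmetric Laplace law that underlies quantile regression. The law $N(b,s^2)$ is covered with $\kappa=1+b^2/(4s^2)$.

*Remark:* Model (2.2) does not make quantile regression robust, even with $\varepsilon=0$. Take $p$ equal groups of rows in general position, with the rows of group $l$ within $1/(2p)$ of the $l$th coordinate vector. Given any weights depending on $X$, put positive outliers in the group of largest total weight. The weighted absolute loss then decreases as one moves from $\beta^*$ along that coordinate, although the fraction of outliers is only $1/p$.

### 2.3 Bounding the Leverages

For weights $w\in[0,1]^n$, write $W=\operatorname{diag}(w)$ and $\langle a,b\rangle_w=a^\top Wb$. The leverages are $h_j=w_jx_j^\top(X^\top WX)^+x_j$, and they sum to at most $p$. Set

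$$L=\lceil 8\log n\rceil,\qquad \rho=(60L)^{-2}.$$

**Lemma 1.** *For every set $\mathcal A$ of rows there are weights $w\in[0,1]^n$, vanishing outside $\mathcal A$, such that every $h_j\le\rho$ and at most $4p/\rho$ rows of $\mathcal A$ have $w_j<1$. For rational $X$ they are computed from $(X,\mathcal A)$ in deterministic polynomial time.*

*Proof.* See Appendix A.

### 2.4 Deleting Observations by Extrapolated Residuals

The procedure, RAndom Deletion by Extrapolated Residuals (RADER), runs in an artificial continuous time $t$. Each observation carries its own clock $u_j$ and an accumulated residual $\psi_j$.

---

**Algorithm 1** (RADER). *Input:* $X,y$.

1. Set $\mathcal A=\{1,\dots,n\}$ and $u_j=\psi_j=\Lambda_j=0$. Draw independent standard exponential variables $E_1,\dots,E_n$.
2. Compute the weights of Lemma 1 and a weighted least squares fit $\hat\beta$, and add $\hat\beta$ to a list. For $w_j>0$ let $r_j=(y_j-x_j^\top\hat\beta)/(1-h_j)$ be the leave-one-out residual.
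3. Let time run, with
$$du_j=w_j(1-h_j)\,dt,\qquad d\psi_j=r_j\,du_j,\qquad z_j=r_j+\tfrac12\Big(r_j-\frac{\psi_j}{u_j}\Big),\qquad d\Lambda_j=z_j^2\,du_j,$$
where $z_j=r_j$ if $u_j=0$.
4. When $\Lambda_j$ reaches $E_j$ for some $j\in\mathcal A$, delete $j$ from $\mathcal A$ and return to step 2.

---

Thus observation $j$ is deleted with intensity $z_j^2\,du_j/dt$. The list has at most $n+1$ entries, and the algorithm uses no knowledge of $k$, $\kappa$ or $\theta$. Appendix F explains how step 3 is carried out in polynomial time. Write $\hat\beta(t)$ for the fit in use at time $t$.

The quantity $z_j$ moves the residual away from its running mean $\bar r_j=\psi_j/u_j$. For any step function $r(u)$ with running mean $\bar r$, we have $d(u\bar r^2)/du=r^2-(r-\bar r)^2$. Hence $\int_0^u(r-\bar r)^2\le\int_0^ur^2$, and

$$\int_0^u\big(r+\tfrac12(r-\bar r)\big)^2\le\frac94\int_0^u r^2.\tag{2.3}$$

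By (2.3), the expected number of deletions is controlled by the time integral of the residual sum of squares. The normal equations bound that integral by a noise term plus $2\sum_i\gamma_i\psi_i$. The central result is that each outlier contributes a bounded amount to this sum.

**Lemma 2.** *Assume (2.2) and fix $T<\infty$. Let $\zeta$ be the first time at which $a_i^2u_i=\kappa^2e^L$ for some $i\in\mathcal S$, or $T$ if that is earlier. Then*

$$\mathbb E[\gamma_i\psi_i(\zeta)]\le400\,\kappa\quad(i\in\mathcal S),\qquad\qquad \mathbb P(\zeta<T)\le 89/n.$$

*Proof.* See Appendix B.

*Remark:* Informally, an outlier with residual $r$ survives for a time of about $r^{-2}$ and contributes about $\gamma_i/r$. This is large when the outlier is masked, so the proof must use cancellation between the two signs of $r$. The leverage bound keeps the other deletions from revealing $\gamma_i$. The extrapolation, with its coefficient $1/2$, preserves the cancellation while the fit moves.

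## 3 Robust Fitting with a Dimension-Free Fraction of Outliers

Let $\hat\beta_\theta$ be the entry of the RADER list with the smallest value of $Q_\theta$.

**Theorem 1.** *Under (2.2), for every design, every set $\mathcal S$ and every $\theta>0$,*

$$\mathbb E\,Q_\theta(\hat\beta_\theta)\le C\Big(\kappa k+\frac{\|\varepsilon\|^2}{\theta^2}+p\log^2n\Big).\tag{3.1}$$

*If $\varepsilon=0$, then $\mathbb E\,Q_0(\hat\beta_0)\le C(\kappa k+p\log^2 n)$.*

The first consequence needs no division of the errors into good and bad ones.

**Corollary 1.** *Suppose the errors $y_j-x_j^\top\beta^*$ are independent and each is unimodal about zero. Their laws may depend on $j$ and on $X$ in any way. Then for every $\theta>0$,*

$$\mathbb E\,Q_\theta(\hat\beta_\theta)\le C\big(\mathbb E\,Q_\theta(\beta^*)+p\log^2n\big).$$

**Corollary 2** (least trimmed squares). *Assume (2.2) and $C(\kappa k+p\log^2n)\le m<n$. With probability at least $0.9$, the list contains a fit whose $n-m$ smallest squared residuals sum to at most $C\|\varepsilon\|^2$.*

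**Corollary 3** (exact recovery). *Assume (2.2) with $\varepsilon=0$, and suppose any $p$ rows outside $\mathcal S$ are linearly independent. Let $0<\delta\le1/2$. If*

$$k\le cn/\kappa\qquad\text{and}\qquad n\ge Cp\log^2 n\,\log(1/\delta),$$

*then $O(\log(1/\delta))$ runs of RADER recover $\beta^*$ exactly with probability at least $1-\delta$.*

*Proofs.* See Appendix C.

*Remark:* The independence condition in Corollary 3 is purely qualitative. The uncontaminated rows may lie arbitrarily close to a hyperplane, as in the example of Section 2.2.

## 4 Estimation under Serially Correlated Errors

Theorem 1 allows any noise vector $\varepsilon$ and controls the residuals. For Gaussian noise, the fitted values are accurate to well below the noise level when the contamination is small. The next result covers every stationary Gaussian autoregression, with $\sigma^2$ equal to $2\pi$ times the maximum of its spectral density. The order and coefficients of the autoregression need not be known.

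**Theorem 2.** *Assume (2.2), where $\varepsilon$ is centered Gaussian with covariance at most $\sigma^2I$ and is independent of the $U_i$. Let*

$$\frac{\kappa k+p\log^2n}{n}\le\eta\le\frac12,\qquad \theta\ge C\sigma\log(1/\eta),\qquad\theta>0,$$

*and let $t$ be an independent uniform time in $[0,\theta^{-2}]$. Then for every design,*

$$\mathbb E\,\frac1n\sum_{j=1}^n\min\Big\{\big(x_j^\top(\hat\beta(t)-\beta^*)\big)^2,\ \theta^2\Big\}\le C\eta\,\theta^2.$$

*Proof.* See Appendix D.

*Remark:* With the smallest permitted $\theta$, the bound is $C\sigma^2\eta\log^2(1/\eta)$. The fitted values are therefore consistent in this loss whenever $\kappa k=o(n)$ and $p\log^2n=o(n)$. When $\kappa k=O(p)$, the rate is within logarithmic factors of $\sigma^2p/n$, the rate of least squares under white noise with no outliers. Truncation of the loss is necessary, since a direction of $\beta^*$ may be seen only through outliers.

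## 5 Necessity of Randomness in the Outliers

As $\kappa\to\infty$, model (2.2) approaches the worst case. The factor $\kappa$ in (3.1) cannot be replaced by a subpolynomial one.

**Theorem 3.** *There is $c>0$ such that the following holds for every sufficiently large integer $\kappa$. Unless NP = RP, no randomized polynomial-time algorithm, given $(X,y,\theta)$, satisfies*

$$\mathbb E\,Q_\theta(\hat\beta)\le\kappa^{c}\Big(k+\frac{\|\varepsilon\|^2}{\theta^2}+p\log^2n\Big)$$

*throughout model (2.2).*

*Proof.* See Appendix E, which adapts the reduction of Arora et al. (1997).

## 6 Conclusions

The computational hardness of robust regression depends on outliers whose values are precisely coordinated. Once each value is uncertain by a constant factor, a constant fraction of outliers can be handled in polynomial time, for any design and any positions.

The results have limits. The constants are large and have not been optimized, so the tolerated fraction is far below $1/2$. For the same reason, the bounds say nothing at the sample sizes of present instrumental temperature records. The model also excludes outliers that re-enter the design as lagged responses. It remains open whether $p\log^2n$ can be replaced by $p$, and what the largest tolerable fraction is for unimodal errors.

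# Appendix

## A Proof of Lemma 1

Choose $D\subseteq\mathcal A$ to minimize $\operatorname{rank}(\mathcal A\setminus D)+\rho|D|/2$, where the rank of a set is that of its rows. This function is submodular, so it can be minimized in polynomial time (Grötschel, Lovász and Schrijver 1981). Comparison with $D=\emptyset$ gives $|D|\le2p/\rho$. Let $\mathcal A'=\mathcal A\setminus D$ have rank $q$. By minimality,

$$q-\operatorname{rank}(\mathcal A'\setminus D')\le\rho|D'|/2\qquad\text{for all }D'\subseteq\mathcal A'.\tag{A.1}$$

Start with weight $1$ on $\mathcal A'$ and $0$ elsewhere. While some $h_j>\rho$, halve the first such $w_j$.

Just after a halving, $h_j\ge\rho/2$, and lowering other weights cannot lower $h_j$. Since $\sum_j h_j\le p$, at most $2p/\rho$ rows are ever halved.

It remains to bound the number $m$ of halvings. If $q=0$ there are none. Otherwise restrict $X$ to the rows in $\mathcal A'$ and to $q$ independent columns. Each halving multiplies $\det(X^\top WX)$ by $1-h_j/2\le e^{-\rho/2}$.

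Write $w_j=2^{-m_j}$, and choose a row basis $\mathcal B$ greedily in increasing order of $m_j$. By (A.1), for each $l\ge1$ the basis contains at most $(\rho/2)\,\#\{j:m_j\ge l\}$ rows with $m_j\ge l$. Thus $\sum_{j\in\mathcal B}m_j\le\rho m/2$. The Cauchy–Binet formula now gives

$$\det(X_{\mathcal B})^2\,2^{-\rho m/2}\le\det(X^\top WX)\le\det(X^\top X)\,e^{-\rho m/2}.$$

So $m$ is finite, and for rational $X$ it is polynomial in the input length. ∎

## B Proof of Lemma 2

Fix $i\in\mathcal S$ and condition on the other outliers. Multiplying $y$ by $\alpha\neq0$ and time by $\alpha^{-2}$ preserves the algorithm and the product $\gamma_i\psi_i$, so we may take $a_i=\kappa$. In this appendix $\gamma$ denotes the scalar $\gamma_i$. It has density $f(\gamma)=(\gamma/\kappa)^{\kappa-1}$ on $(0,\kappa)$. Put $g(\gamma)=(\gamma/\kappa)^\kappa$, so that

$$g'=f,\qquad g(0)=0,\qquad g(\kappa)=1,\qquad \gamma f=\kappa g,\qquad \int_0^\kappa g\le1 .$$

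For $\mu\in\{\frac12,1\}$, let $\mathbb E_{\gamma,\mu}$ denote expectation given $\gamma$ when the deletion intensity of $i$ is multiplied by $\mu$. Define

$$\langle Y\rangle_\mu=\int_0^\kappa g(\gamma)\,\mathbb E_{\gamma,\mu}Y\,d\gamma .$$

The first claim of the lemma is that $\langle\psi_i(\zeta)\rangle_1\le400$.

***A. Pathwise identities.*** Drop the index $i$. Regard all quantities as functions of $s=\log u$, and write primes for derivatives in $s$. Let $\bar s=\log u(\zeta)\in[-\infty,L]$, and let $\mathbf 1_s$ indicate the event $\{\bar s\ge s\}$. Define

$$Z=\int_0^uz\,du,\qquad \xi=\frac Z{\sqrt u},\qquad v=\sqrt u\,z-\xi,\qquad B=\frac{2(Z-\psi)}{\sqrt u}.$$

For small $u$ the residual is constant. There $v=B=0$, and $\xi\to0$ as $u\to0$. Differentiating, and using $\psi/\sqrt u=\xi-B/2$, gives

$$\xi'=\frac\xi2+v,\qquad \Lambda'=(\xi+v)^2=2\xi\xi'+v^2,\qquad \sqrt u\,r=\xi+B',\qquad v=\frac32B'+\frac14B.\tag{B.1}$$

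With integrals over $(-\infty,s]$, it follows that $\Lambda=\xi^2+\int v^2$ and $\int v^2\ge\frac38B^2+\frac1{16}\int B^2$. Also $\xi'^2\le(\Lambda'+v^2)/2$. Hence

$$\xi^2\le\Lambda,\qquad B^2\le\tfrac83\Lambda,\qquad \int B^2\le16\Lambda,\qquad\int\xi'^2\le\Lambda,\qquad|\psi|\le2\sqrt{u\Lambda}.\tag{B.2}$$

Finally, $\mu\Lambda\le E_i$ at all times. So $\Lambda(\bar s)$ has all moments, uniformly in $\gamma$, and its mean is at most $1/\mu$.

***B. Integration by parts.*** Call the list of deletion times and deleted indices the *history*. The weights, the clocks and $\zeta$ are functions of the history that do not involve $\gamma$. Let $\partial$ denote differentiation in $\gamma$ with the history fixed. Since $r_i$ is a leave-one-out residual, $\partial r_i=\partial z_i=1$. Therefore

$$\partial\xi=\sqrt u,\qquad\partial v=\partial B=0,\qquad \partial\Lambda=2Z.$$

On $\{\bar s\ge s\}$, consider the history up to the moment when $u$ reaches $e^s$. Its density is

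$$\mathcal L=\prod_{l}\Big(z_{j_l}^2\frac{du_{j_l}}{dt}\Big)(t_l-)\ \exp\Big(-\sum_{j\ne i}\Lambda_j-\mu\Lambda\Big),$$

where the product runs over the deletions $(t_l,j_l)$, all with $j_l\ne i$. Thus $\partial\mathcal L=(M_s-2\mu Z)\mathcal L$. Here $M_s$ is the value at that moment of the martingale

$$\sum_{j\ne i}\int\frac{2\,\partial z_j}{z_j}\,(dN_j-d\Lambda_j),$$

where $N_j$ is the deletion indicator of $j$ and the integrand is taken to be $0$ when $z_j=0$.

For $j\neq i$ we have $\partial r_j=-H_{ji}/(1-h_j)$, with $H_{ji}=w_ix_j^\top(X^\top WX)^+x_i$. Since $\sum_{j\ne i}w_jH_{ji}^2=w_ih_i(1-h_i)$, we get

$$\sum_{j\neq i}(\partial r_j)^2\,du_j\le2\rho\,du_i .$$

Apply (2.3) to each $\partial r_j$. The predictable quadratic variation of the martingale is then at most $4\sum_{j\ne i}\int(\partial z_j)^2du_j\le18\rho\,u_i$. Stopping when $u$ reaches $e^s$, when $i$ is deleted, or at $\zeta$, whichever comes first, gives

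$$\mathbb E_{\gamma,\mu}[M_s^2\mathbf 1_s]\le18\rho\,\mathbb E_{\gamma,\mu}\,e^{\bar s\wedge s}.\tag{B.3}$$

Let $F$ be either $\xi/2+v$ or $\frac12+B(\xi/2+v)$, and let $0\le s_1\le L$. Then

$$\partial(F\mathcal L)=\big[FM_s-e^{s/2}(2\mu\xi F-F_\xi)\big]\mathcal L .$$

Multiply by $g$, integrate by parts in $\gamma$, and integrate over histories and over $s$. The bounds (B.2) and (B.3) justify Fubini's theorem. The result is

$$\int_0^{s_1}e^{s/2}\big\langle(2\mu\xi F-F_\xi)\mathbf 1_s\big\rangle_\mu ds=\int_0^{s_1}\langle FM_s\mathbf 1_s\rangle_\mu\,ds+\int_0^\kappa fG\,d\gamma-G(\kappa),\tag{B.4}$$

where $G(\gamma)=\mathbb E_{\gamma,\mu}\int_0^{s_1}F\mathbf 1_s\,ds$.

***C. Survival of the outlier.*** In this part $\mu=\frac12$. Write $\mathcal N[Y]=\int_0^Le^{s/2}\langle Y\mathbf 1_s\rangle_{1/2}\,ds$. Let $\mathcal D$ be the event that $i$ is deleted by time $\zeta$, and put

$$R(s_1)=\Big\langle e^{(\bar s\wedge s_1)/2}\,\mathbf 1_0\,\big(1-\mathbf 1\{\mathcal D,\ \bar s\le s_1\}\big)\Big\rangle_{1/2}\ \ge\ e^{s_1/2}\langle\mathbf 1_{s_1}\rangle_{1/2}.$$

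The deletion of $i$ has compensator $\Lambda/2$, so

$$R(s_1)=\langle\mathbf 1_0\rangle_{1/2}+\frac12\int_0^{s_1}e^{s/2}\big\langle(1-\Lambda')\mathbf 1_s\big\rangle_{1/2}\,ds.\tag{B.5}$$

Let $J=1+\sup_{s_1\le L}R(s_1)+\mathcal N[v^2]$, which is finite. We show that $J\le88$.

Clearly $\mathcal N[1]\le LJ$. From (B.5) and $R(L)\ge0$ we get $\mathcal N[\Lambda']\le2+L\sup R\le2LJ$, and hence $\mathcal N[\xi'^2]\le2LJ$. By (B.3),

$$\langle M_s^2\mathbf 1_s\rangle_{1/2}\le18\rho\Big(1+\int_0^se^{s'}\langle\mathbf 1_{s'}\rangle_{1/2}\,ds'\Big)\le36\rho Je^{s/2}.$$

The Cauchy–Schwarz inequality and the choice $\rho=(60L)^{-2}$ now give

$$\int_0^L\big\langle(1+|\xi'|)\,|M_s|\mathbf 1_s\big\rangle_{1/2}\,ds\le(1+\sqrt2)\sqrt{LJ}\,\sqrt{36\rho LJ}\le\frac J4.\tag{B.6}$$

Apply (B.4) with $F=\xi'$. By (B.1), $2\mu\xi F-F_\xi=(\Lambda'-v^2-1)/2$. The integral defining $G$ telescopes, so $|G|\le2\,\mathbb E_{\gamma,1/2}\sqrt{\Lambda(\bar s)}\le3$. Substitution in (B.5) yields

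$$R(s_1)+\frac12\int_0^{s_1}e^{s/2}\langle v^2\mathbf 1_s\rangle_{1/2}\,ds\le7+\frac J4 .$$

Thus $J\le1+3(7+J/4)$, that is, $J\le88$.

***D. Tail bound.*** On histories in which $i$ has not been deleted, the law with $\mu=1$ has density $e^{-\Lambda/2}$ relative to the law with $\mu=\frac12$. Hence $\langle\mathbf 1_s\rangle_1\le88e^{-s/2}$.

For $0<q\le1$ we have $\mathbb P(\gamma<\kappa q)\le q$, and $f\le g/q$ on $[\kappa q,\kappa]$. Taking $q=e^{-s/4}$ shows that, for the actual algorithm,

$$\mathbb P(\bar s\ge s)\le89e^{-s/4}\qquad(0\le s\le L).\tag{B.7}$$

The case $s=L$, summed over $i\in\mathcal S$, gives $\mathbb P(\zeta<T)\le89/n$.

***E. The contribution of the outlier.*** Now let $\mu=1$. By (B.2), $|B|e^{-\Lambda/2}\le1$. So on histories in which $i$ is still active, a factor $|B|$ can be dropped by passing to $\mu=\frac12$.

By (B.1), $\psi'=e^{s/2}(\xi+B')$. Integration by parts in $s$ gives

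$$\psi(\bar s)=\psi(\bar s\wedge0)+\mathbf 1_0\big(e^{\bar s/2}B(\bar s)-B(0)\big)+\int_0^Le^{s/2}\Big(\xi-\frac B2\Big)\mathbf 1_s\,ds .$$

By (B.2), the terms $\psi(\bar s\wedge0)$ and $\mathbf 1_0B(0)$ each contribute at most $2$ to $\langle\psi(\bar s)\rangle_1$. The term $\mathbf 1_0e^{\bar s/2}B(\bar s)$ contributes at most $R(L)\le J$ off $\mathcal D$. On $\mathcal D$ it contributes $\int_0^Le^{s/2}\langle B\Lambda'\mathbf 1_s\rangle_1ds$, by compensation. Therefore

$$\langle\psi(\bar s)\rangle_1\le4+J+\int_0^Le^{s/2}\Big\langle\big(\xi+B(\Lambda'-\tfrac12)\big)\mathbf 1_s\Big\rangle_1ds .$$

For $F=\frac12+B\xi'$, the identities (B.1) give

$$\xi+B(\Lambda'-\tfrac12)=(2\xi F-F_\xi)+Bv^2 .$$

The term $Bv^2$ contributes at most $\mathcal N[v^2]\le J$. To the other term apply (B.4) with $s_1=L$. Its martingale part is at most $J/4$, by (B.6).

It remains to bound the terms involving $G$. We have $G=\frac12\mathbb E_{\gamma,1}\bar s_++G_1$, where (B.2) gives

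$$|G_1|\le\mathbb E_{\gamma,1}\int_0^L|B\xi'|\mathbf 1_s\,ds\le4\,\mathbb E_{\gamma,1}\Lambda(\bar s)\le4 .$$

The first summand of $G$ is nonnegative, so it may be discarded from $-G(\kappa)$. By (B.7),

$$\int_0^\kappa fG\,d\gamma-G(\kappa)\le\tfrac12\mathbb E\,\bar s_++8\le186.$$

Altogether $\langle\psi(\bar s)\rangle_1\le190+9J/4\le400$. ∎

## C Proofs of Theorem 1 and Its Corollaries

***Theorem 1.*** Let $T=\theta^{-2}$ and $V(t)=\|y-X\hat\beta(t)\|_w^2$. The normal equations give

$$V=\langle y-X\hat\beta,\ \varepsilon+\gamma\rangle_w\le\frac V2+\frac{\|\varepsilon\|^2}2+\sum_{i\in\mathcal S}\gamma_i\frac{d\psi_i}{dt}.$$

By Lemma 2,

$$\mathbb E\int_0^\zeta V\,dt\le T\|\varepsilon\|^2+800\kappa k .$$

Let $N$ be the number of deletions by time $\zeta$. By (2.3) and $h_j\le\frac12$,

$$\mathbb EN=\mathbb E\sum_j\Lambda_j(\zeta)\le\frac92\,\mathbb E\int_0^\zeta V\,dt .$$

If $\zeta=T$, choose $t\le T$ minimizing $V$. At that time all but $N+4p/\rho$ rows have weight one, so

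$$Q_\theta(\hat\beta(t))\le N+\frac{4p}\rho+TV(t)\le N+\frac{4p}\rho+\int_0^\zeta V\,dt .$$

The event $\zeta<T$ contributes at most $89$ to the expectation, because $Q_\theta\le n$. This proves (3.1). The list is finite and does not depend on $\theta$, so the case $\varepsilon=0$, $\theta=0$ follows by monotone convergence. ∎

***Corollary 1.*** By Khinchine's theorem the $j$th error can be written $a_jU_j$, with $a_j$ random and all factors independent. Condition on every $a_j$, and on those $U_j$ with $|a_j|\le\theta$. Put these small errors into $\varepsilon$, and let $\mathcal S=\{j:|a_j|>\theta\}$.

Then $\|\varepsilon\|^2/\theta^2\le Q_\theta(\beta^*)$. Each $j\in\mathcal S$ contributes at least $U_j^2$ to $Q_\theta(\beta^*)$, so $\mathbb E|\mathcal S|\le3\,\mathbb EQ_\theta(\beta^*)$. Apply (3.1) with $\kappa=1$. ∎

***Corollary 2.*** Take $\theta^2=C'\|\varepsilon\|^2/m$. For large constants, the bound of Theorem 1 is at most $m/10$. Apply Markov's inequality and the observation following (2.1). ∎

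***Corollary 3.*** Take $b=2\lceil\log_2(1/\delta)\rceil$ disjoint blocks of $n'=\lfloor n/b\rfloor$ rows, and run RADER on each. At least half the blocks contain at most $2k/b$ outliers.

On such a block, Theorem 1 and Markov's inequality show that, with probability at least $1/2$, some listed fit is exact on $n'/2$ rows. At least $p$ of these rows lie outside $\mathcal S$, so that fit is $\beta^*$. The blocks are independent, so $\beta^*$ is listed with probability at least $1-\delta$.

Return the listed fit that is exact on the most rows of the full data. The vector $\beta^*$ is exact on $n-k$ rows, and any other vector is exact on at most $k+p-1<n-k$. ∎

## D Proof of Theorem 2

Rescale so that $\theta=T=1$. Let $b^2=c_0/\log(1/\eta)$, where $c_0$ is a small absolute constant and $b\le1/4$. By the assumption on $\theta$ we may suppose $\sigma^2\le b^2/(4\log(1/\eta))$. Gaussian tail bounds then give

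$$\mathbb E\,\Xi\le C\eta n,\qquad\text{where }\ \Xi=\sum_j(1+\varepsilon_j^2)\mathbf 1\{|\varepsilon_j|>b\}.$$

Put $\Delta(t)=X(\hat\beta(t)-\beta^*)$, $d=\gamma-\Delta$ and $D=\int_0^\zeta\|d\|_w^2\,dt$. The mean of $D$ is finite, since $\|d\|_w\le2\|\varepsilon\|+\|\gamma\|$. The residual vector $\varepsilon+d$ is $w$-orthogonal to $\Delta$. Lemma 2, applied given $\varepsilon$, therefore yields

$$\mathbb ED+\mathbb E\int_0^\zeta\langle\varepsilon,d\rangle_w\,dt=\mathbb E\sum_i\gamma_i\psi_i(\zeta)\le400\kappa k.\tag{D.1}$$

The task is to bound the cross term, although the weights depend on $\varepsilon$.

***A. Exceptional rows.*** Let $\delta_j^2=\int_0^\zeta(z_j-\varepsilon_j)^2\,du_j$. We have $r_j-\varepsilon_j=(d_j+h_j\varepsilon_j)/(1-h_j)$, so (2.3) applied to $r_j-\varepsilon_j$ gives

$$\sum_j\delta_j^2\le9(D+p+\Xi).\tag{D.2}$$

Let $O_0$ consist of $\mathcal S$ and all $j$ with $|\varepsilon_j|>b$ or $\delta_j\ge\frac12$. For $j\notin O_0$ we have $\Lambda_j(\zeta)\le(b+\frac12)^2<1$. Such a row stays active until $\zeta$ if it belongs to $K=\{j:E_j\ge1\}$.

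There are at most $(Cn)^p$ sets of the form $\Gamma=\{j:|x_j^\top\beta|>1\}$. The set $K$ contains each index independently with probability $1/e$. By Chernoff's bound and a union bound, $m_0=\max_\Gamma(|\Gamma|-6|\Gamma\cap K|)$ has mean at most $Cp\log n$. Put $m=m_0+6|O_0|+24p/\rho$. Then

$$\mathbb Em\le C(\eta n+\mathbb ED).\tag{D.3}$$

For every $t\le\zeta$ and $\lambda>0$,

$$\#\{j:|\Delta_j|>\lambda\}\le m+6\,\#\{j:w_j=1,\ |d_j|>\lambda\}.$$

Let $O=O(t)$ consist of $O_0$, the active rows with $w_j<1$, and the $m\wedge n$ rows with the largest $|\Delta_j|$. Integrating over $\lambda$ gives

$$|O|\le2m,\qquad\sum_{j\notin O}\Delta_j^2\le6\|d\|_w^2.\tag{D.4}$$

***B. The retained noise.*** Let $I_j=1-N_j$ indicate that $j$ is active. Variation of constants gives

$$I_j(t)=e^{-\varepsilon_j^2t}-\int_0^te^{-\varepsilon_j^2(t-t')}(dN_j-d\Lambda_j)-\int_0^te^{-\varepsilon_j^2(t-t')}(d\Lambda_j-\varepsilon_j^2I_j\,dt').$$

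Let $Y_j$ be the first integral, stopped when $\Lambda_j$ reaches $1$, and define

$$\Phi_j=\varepsilon_je^{-\varepsilon_j^2t}-\varepsilon_j\mathbf 1\{|\varepsilon_j|\le b\}\,Y_j .$$

For $j\notin O_0$ and $t\le\zeta$ the stopping has no effect. The second integral is then at most $\delta_j(\delta_j+2b)+\omega_j\le\delta_j+\omega_j$ in absolute value, where $\omega_j=\int_0^\zeta(I_j\,dt'-du_j)$. Since $0\le\omega_j\le1$ and $\sum_j\omega_j\le5p/\rho$,

$$\sum_{j\notin O_0}(\varepsilon_jI_j-\Phi_j)^2\le2b^2\Big(\sum_j\delta_j^2+\frac{5p}\rho\Big).\tag{D.5}$$

For fixed $t$, the vector $\Phi$ is sub-Gaussian with variance proxy $6b^2$. Indeed, its first part is an odd 1-Lipschitz function of $\varepsilon$, so it has proxy $\sigma^2\le b^2$ by Gaussian concentration.

For the second part, condition on the data. The processes $N_j$ have no common jumps, and each stopped compensator is at most $1$. If all $|\alpha_j|\le1$, the exponential supermartingale gives $\mathbb E\exp\langle\alpha,Y\rangle\le\exp\|\alpha\|^2$. Coordinates with $|\alpha_j|>1$ satisfy $\alpha_jY_j\le\alpha_j^2$, because $|Y_j|\le1$. The inequality therefore holds for all $\alpha$, and the second part has proxy $2b^2$.

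Let $P_O$ project onto the span of the columns of $X$ and the coordinate vectors indexed by $O$. For a fixed set $O$, sub-Gaussianity gives

$$\mathbb E\exp\big(\|P_O\Phi\|^2/(24b^2)\big)\le2^{(p+|O|)/2}.$$

Sum over all sets with weights $(\eta/\sqrt2)^{|O|}$ and apply Jensen's inequality. For any random set $O$ this gives

$$\mathbb E\|P_O\Phi\|^2\le Cb^2\big(\mathbb E|O|\log(1/\eta)+p+\eta n\big).\tag{D.6}$$

We use (D.6) with $O(t)$, taken to be empty when $t>\zeta$.

***C. Conclusion.*** Let $t\le\zeta$. The rows in $O$ contribute at most $\|d\|_w(b^2|O|+\Xi)^{1/2}$ to $|\langle\varepsilon,d\rangle_w|$. Outside $O$ we have $w_j=I_j$ and $d_j=-\Delta_j$, and the vector $\Delta\mathbf 1_{O^c}$ lies in the range of $P_O$. By (D.2), (D.4) and (D.5),

$$|\langle\varepsilon,d\rangle_w|\le\tfrac12\|d\|_w^2+C\big(\|P_O\Phi\|^2+b^2(m+D)+\Xi+p/\rho\big).$$

Insert this in (D.1), and use (D.3) and (D.6). The result is $\mathbb ED\le C\eta n+Cc_0\,\mathbb ED$. For small $c_0$ it follows that $\mathbb ED\le C\eta n$.

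Finally, (D.4) and Lemma 2 give

$$\mathbb E\int_0^1\sum_j\min\{\Delta_j^2,1\}\,dt\le\mathbb E(2m+6D)+89\le C\eta n.\qquad∎$$

## E Proof of Theorem 3

A label cover instance is a bipartite graph with a map $\pi_{vw}:[m]\to[m]$ on each edge $(v,w)$. A labelling satisfies the edge if $\pi_{vw}$ sends the label of $v$ to that of $w$. We use the following consequence of the PCP theorem and parallel repetition (Raz 1998). For each $\delta\in(0,\frac12)$ there is $m\le\delta^{-C}$ for which it is NP-hard to distinguish satisfiable instances from those in which every labelling satisfies at most a fraction $\delta$ of the edges.

Put $g=\lceil\kappa^c\rceil$, $\delta=1/(600g^2)$ and $\theta=1/(20m^2)$. Introduce a coefficient $\beta_{v,l}$ for each vertex and label. For each edge $(v,w)$, write down once the $2m$ *soft* equations $\beta_{v,l}=0$ and $\beta_{w,l}=0$. Write down $33g$ times each of the *hard* equations

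$$\sum_l\beta_{w,l}=1,\qquad\sum_{l:\,\pi_{vw}(l)=l'}\beta_{v,l}=\beta_{w,l'}\quad(l'\in[m]).$$

Repeat the whole system polynomially many times, until $k\ge p\log^2n$, where $k$ is twice the number of edge copies. Then $n\le66gmk$. Call an equation *violated* by $\beta$ if its two sides differ by at least $2\theta$.

Add independent noise $1-U_j^{1/\kappa}$ to every response, generating digits as they are read, and run the supposed algorithm. Accept if its output violates at most $8gk$ of the unperturbed equations. Each noise term has second moment at most $2/\kappa^2$. If $c$ is small and $\kappa$ is large, then $2n/(\kappa\theta)^2\le k$.

*Satisfiable instances.* Let $\beta^*$ be the indicator vector of a satisfying labelling. It fails exactly $k$ equations, each with residual $-1$. After perturbation these residuals are $-U_j^{1/\kappa}$, so (2.2) holds with $\mathbb E\|\varepsilon\|^2/\theta^2\le k$.

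A violated equation has either a perturbed residual or a noise term of size at least $\theta$. The expected number of violations is thus at most $3gk+k\le4gk$. We accept with probability at least $1/2$.

*Soundness.* Suppose some $\beta$ violates at most $8gk$ equations. Then at least half the edges have at most $32g$ violations per copy, and so have no hard violation. Give each vertex the list of labels $l$ with $|\beta_{v,l}|\ge2\theta$. On each such edge the two lists have total size at most $32g$.

The hard equations give a label $l'$ with $\beta_{w,l'}\ge0.9/m$. They then give a label $l\in\pi_{vw}^{-1}(l')$ with $\beta_{v,l}\ge0.8/m^2$. Both labels are listed. Choosing labels uniformly from the lists satisfies an expected fraction at least $1/(512g^2)>\delta$ of the edges. Instances of value at most $\delta$ are therefore never accepted, and NP = RP. ∎

## F Implementation Details

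Between deletions, $r_j$ and $\alpha_j=r_ju_j-\psi_j$ are constant, and $z_j=r_j+\alpha_j/(2u_j)$. As the clock moves from $u_0$ to $u$, the quantity $\Lambda_j$ increases by

$$r_j^2(u-u_0)+r_j\alpha_j\log\frac u{u_0}+\frac{\alpha_j^2}4\Big(\frac1{u_0}-\frac1u\Big).$$

The last two terms are absent if $u_0=0$. The next deletion is found by solving at most $n$ monotone scalar equations.

While $V>0$, another deletion occurs almost surely. For Section 3 one may stop as soon as $V=0$, since the proof uses only the smallest value of $V$. A run thus needs at most $n+1$ weight computations and least squares fits, and $O(n^2)$ scalar equations, whatever the value of $y$. The exact-fit statements refer to exact arithmetic on the real responses.

For a given $\theta>0$, finite precision suffices, and the process is needed only up to time $\theta^{-2}$. All intensities are at most $2^b$ and all nonzero clock rates are at least $2^{-b}$, where $b$ is polynomial in the length of $X$ and in $\log(2+\|y\|)$. Hence, except with probability $n^22^{b-b'}$, all waiting times between deletions exceed $2^{-b'}$.

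On that event the intensities are Lipschitz functions of $y$ and of the earlier deletion times, with constants whose logarithms are polynomial. Now round these quantities to a number of digits polynomial in $n$, $b$, $b'$ and $|\log\theta|$, and solve the scalar equations by bisection. This changes the law of the deletion sequence by an exponentially small amount in total variation. The criteria in Theorems 1 and 2 are bounded, so both theorems remain valid.
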